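\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\pd}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\myproof}{\noindent\textsc{Proof:}\ }
\newcommand{\myendproof}{\hspace*{\fill}{\bf\small Q.E.D.}\medskip}

\begin{document}

\title{Asymptotic Profiles for Nonlinear Schr\"odinger Equations\\
with Large Initial Data in a Medium with an Edge}
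\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Schr\"odinger equation in $\R^3$ with a compactly supported potential, when the nonlinearity acts in a bounded body with an edge. The cosine of the angle at the edge is assumed to be transcendental, and the medium and the solution are assumed to be symmetric under one reflection. We prove that every solution bounded in $H^1$ converges in $L^p$, $2<p<6$, to the set of nonlinear bound states. In the defocusing case this covers all symmetric data of finite energy. There is no smallness assumption, no condition on the spectrum of the linear Hamiltonian, no Fermi golden rule, and no generic perturbation of the equation. The proof shows that a solution which does not radiate has a single frequency. Its time spectrum is known only to lie in a half-line, so the usual argument by the Titchmarsh theorem does not apply. We obtain the missing information from the logarithmic terms of the solution at the edge, by degenerating the wedge to a half-plane.
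\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{Sch}
i\pd_t\psi=(-\Delta+V)\psi+g|\psi|^2\psi,\qquad \psi(0)=\psi_0\in H^1(\R^3),
\end{equation}
where $V(x)$ and $g(x)$ are real and bounded. It is locally well posed in $H^1$, and it conserves the $L^2$ norm and the energy
\[
\int \tfrac12|\nabla\psi|^2+\tfrac12V|\psi|^2+\tfrac14 g|\psi|^4\,dx ,
\]
see \cite{Caz}. If $g\ge0$, every solution is therefore global and bounded in $H^1$. A \emph{nonlinear bound state} is a solution $Q\in H^1$ of
\begin{equation}\label{Qeq}
(-\Delta+V)Q+g|Q|^2Q=EQ,\qquad E\le 0 .
\end{equation}
We count the vacuum $Q=0$ as a bound state. A family of bound states bifurcates from each simple negative eigenvalue of $-\Delta+V$.

Tsai and Yau \cite{TY} considered $g=\pm1$ and small localized data. They assumed that $-\Delta+V$ has two eigenvalues, which satisfy a resonance condition and the Fermi golden rule. They proved that each solution tends locally to the vacuum, to a ground state or to an excited state. Thus radiation destroys every superposition of bound states. One expects this to have nothing to do with the size of the data. For large data, however, there is no normal form in which a golden rule could be stated, and one has to exclude all localized motions with more than one frequency. Our aim is to do this for an explicit class of equations.

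\bigskip

We write $x=(x_1,x_2,x_3)=(r\cos\theta,r\sin\theta,z)$, and call a function \emph{even} if it is invariant under $x_2\mapsto -x_2$. Let $W=\{|\theta|<\alpha/2\}$ be the wedge of angle $\alpha\in(0,2\pi)$.

\medskip\noindent
{\bf Assumption A0}: $V$ and $g$ are real, bounded, even and compactly supported.

\medskip\noindent
{\bf Assumption A1}: Edge condition. In some ball $B$ centered at the origin, $V$ is smooth and $g=\lambda\mathbf 1_W$ with a constant $\lambda\ne0$. The set $B\setminus\overline W$ lies in the unbounded component $\mathcal O$ of $\R^3\setminus\supp g$.

\medskip\noindent
{\bf Assumption A2}: The number $\cos\alpha$ is transcendental.

\medskip

Assumption A2 excludes only countably many angles. For an example, let $T$ be the tetrahedron with vertices $(0,0,\pm1)$ and $(1,\pm a,0)$, where $a>0$ is transcendental. Then A0--A2 hold for $g=\lambda\mathbf 1_T$ and \emph{every} real even $V\in C_c^\infty$. The eigenvalues of $-\Delta+V$ may be of any number and multiplicity, they may satisfy any resonance relation, and zero may be an eigenvalue or a resonance.

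\begin{theorem}\label{th:main}
Assume A0--A2, and let $\mathcal S$ be the set of even nonlinear bound states. Let $\psi\in C([0,\infty);H^1)$ be an even solution of \eqref{Sch} which is bounded in $H^1$. Then
\[
\lim_{t\to\infty}\ \inf_{Q\in\mathcal S}\|\psi(t)-Q\|_{L^p(\R^3)}=0,\qquad 2<p<6 .
\]
More precisely, every sequence $t_j\to\infty$ has a subsequence along which $\psi(t_j+t)\to e^{-iEt}Q$ in $L^p$, locally uniformly in $t$, for some even solution of \eqref{Qeq}. If $g\ge0$, this holds for all even $\psi_0\in H^1$.
\end{theorem}

The main step is a rigidity theorem. Put $F(u)=Vu+g|u|^2u$. We call a bounded, weakly continuous solution $u:\R\to H^1$ \emph{non-radiating} if, for all $t$,
\begin{equation}\label{NR}
u(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}F(u(s))\,ds=i\int_t^\infty e^{i(t-s)\Delta}F(u(s))\,ds .
\end{equation}
Such a solution has neither an incoming nor an outgoing wave.

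\begin{theorem}\label{th:rigid}
Assume A0--A2. Every even non-radiating solution has the form $e^{-iEt}Q$ with $Q\in\mathcal S$. In particular this is true of every even solution on $\R$ whose orbit is precompact in $H^1$. Hence there are no even periodic, quasi-periodic or almost periodic solutions in $H^1$, of any size, other than bound states.
\end{theorem}

Some hypothesis on $g$ is needed, since for $g=0$ a sum of two eigenmodes does not radiate. Even solutions are the same as solutions in the half-space $x_2>0$ with the Neumann condition, so in that domain the theorems apply without a symmetry assumption.

The theorems do not settle the problem for the equation of \cite{TY}, in which $g$ is constant. We also do not treat solutions in $\R^3$ without the reflection symmetry, or angles with algebraic cosine. We prove convergence to the set $\mathcal S$, not to a single orbit, and we obtain no rate.

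\bigskip

For small data the classification of \cite{TY} and \cite{SW} has been extended to many eigenvalues in \cite{NPT,CM1,CM2}, under non-resonance conditions and a golden rule which is assumed. For large data, Tao \cite{T1,T2} constructed compact attractors in high dimensions, and Liu and Soffer \cite{LS} split solutions into a free wave and a weakly localized part. These results do not identify the limiting motions with bound states.

The results closest to Theorem \ref{th:main} are those of Komech and Komech \cite{KK1,KK2}. They proved convergence to the set of solitary waves for Klein--Gordon equations with a point or a mean field nonlinearity. We follow their scheme of studying limit solutions through their time spectrum. In their models the spectrum is compact, and the Titchmarsh convolution theorem reduces it to a point; see also \cite{Com}. The survey \cite[\S5.7.2]{KKo} points out that this fails for the Schr\"odinger equation, where the spectrum is only confined to a half-line. We know of no earlier unconditional identification of the large data attractor for a non-integrable Schr\"odinger equation with bound states whose nonlinearity acts on an open set.

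Two further ideas are borrowed. That corners force radiation is known for the Helmholtz equation \cite{BPS,Bl,EH}, and Elschner and Hu \cite{EH} use for this purpose the logarithmic expansions of Kondrat'ev \cite{Kon}. Our proof of analyticity in time adapts the method of Hale and Raugel \cite{HR}, which was combined with unique continuation in \cite{JL}.

\bigskip

We now outline the proof. Outside the nonlinear medium, a non-radiating solution contains only frequencies $e^{i\omega t}$ with $\omega\ge0$. The same is then true of every coefficient of its expansion at the edge, because these coefficients can be read from outside. The expansion contains all powers of $\log r$, and their coefficients are nonlinear functions of the others. If $c(t,z)$ is the leading coefficient, we find in this way that $|c|^{2k}c$ has non-negative frequencies for every $k$. This forces $|c|$ to be independent of $t$.

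The real difficulty lies in the phase. The function $(e^{it}+\varepsilon)/(1+\varepsilon e^{it})$, $0<\varepsilon<1$, has modulus one and only non-negative frequencies, so no argument based on the modulus excludes it. Such a factor might occur in $c$, or it might appear only in higher coefficients. We therefore proceed as follows.
{\small
\[
\begin{array}{ccccc}
\boxed{\begin{array}{c}\text{Does $c$ vanish at}\\ \text{a complex time?}\end{array}}
&\xrightarrow{\ \text{No}\ }&
\boxed{\begin{array}{c}\text{Does some coefficient}\\ \text{have a second frequency?}\end{array}}
&\xrightarrow{\ \text{No}\ }&\text{bound state}\\[3mm]
\downarrow\text{\scriptsize Yes}&&\downarrow\text{\scriptsize Yes}&&\\
\text{reduced solution}&&\text{reduced solution}&&
\end{array}
\]}
A reduced solution is obtained by keeping the dominant terms of the expansion at a complex time, which is finite in the first case and $i\infty$ in the second. It solves an algebraic system with coefficients in $\Q[\cos\alpha]$. Since $\cos\alpha$ is transcendental, we may specialize it to $1$. The wedge then collapses to a half-plane, and the system becomes simple enough to show that it has no nontrivial solution. The symmetry is used at this point: even harmonic polynomials in $(x_1,x_2)$ are determined by their values on the half-plane.

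\section{Preliminaries}

Throughout we assume A0--A2. For a bounded function $f(t)$, $\spec f$ is the support of its Fourier transform, normalized by $\spec e^{i\omega t}=\{\omega\}$. If $\spec f\subset[0,\infty)$, then $f$ extends to a holomorphic function on $\Im t>0$ bounded by $\sup|f|$. We write $B_\rho=\{|x|<\rho\}$ and fix $R_0$ so that $B_{R_0}$ contains the supports of $V$ and $g$.

\subsection{Non-radiating solutions}

We use the free decay estimates
\begin{equation}\label{decay}
\|e^{it\Delta}f\|_{L^4}\le C|t|^{-3/4}\|f\|_{L^{4/3}},\qquad
\|e^{it\Delta}f\|_{L^\infty}\le C|t|^{-3/2}\|f\|_{L^1}.
\end{equation}
Since $F(u)$ has compact support, they show that the integrals in \eqref{NR} converge in $L^4+L^\infty$. They also show, by density, that $e^{it\Delta}f\to0$ in $L^4$ for $f\in H^1$.

\begin{lemma}\label{th:limit}
Let $\psi$ be as in Theorem \ref{th:main} and $t_j\to\infty$. Along a subsequence, $\psi(t_j+t)$ converges in $L^p$, $2<p<6$, locally uniformly in $t$, to an even non-radiating solution. Every solution on $\R$ with precompact orbit in $H^1$ is non-radiating.
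\end{lemma}

\myproof The derivative $\pd_t\psi$ is bounded in $H^{-1}$. Hence a subsequence of $\psi(t_j+\cdot)$ converges in $L^4(B_\rho)$ for every $\rho$, locally uniformly in $t$, to an even, bounded, weakly continuous solution $u:\R\to H^1$. Consequently $F(\psi(t_j+\cdot))\to F(u)$ in $L^{4/3}$. We have
\[
\psi(t_j+t)=e^{i(t_j+t)\Delta}\psi_0-i\int_{-t_j}^te^{i(t-s)\Delta}F(\psi(t_j+s))\,ds .
\]
The part $s<t-T$ of the integral is $O(T^{-1/2})$ in $L^\infty$, and the rest converges in $L^4$. This gives the first identity in \eqref{NR}, and convergence in $L^4+L^\infty$. Together with the bounds in $L^2$ and $L^6$, this gives convergence in $L^p$.

For a Schwartz function $\varphi$ we have $(e^{-is\Delta}F(\psi(s)),\varphi)=O(s^{-3/2})$. So $e^{-it\Delta}\psi(t)$ has a weak limit $\psi_+\in H^1$, and
\[
\psi(t)=e^{it\Delta}\psi_++i\int_t^\infty e^{i(t-s)\Delta}F(\psi(s))\,ds .
\]
Passing to the limit as before gives the second identity in \eqref{NR}.

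If the orbit of $u$ is precompact, then $e^{i(t-s)\Delta}u(s)\rightharpoonup0$ as $s\to\pm\infty$, and Duhamel's formula gives \eqref{NR}.
\myendproof

From now on $u$ is an even non-radiating solution.

\begin{lemma}[Analyticity]\label{th:an}
For all $\rho$ and $p<\infty$, the functions $u$ and $\bar u$ extend from $\R$ to bounded holomorphic maps from a strip $|\Im t|<\eta$ to $W^{2,p}(B_\rho)$.
\end{lemma}

\myproof Take a larger ball $B'$ containing $B_{R_0}$, and let $X=C_b(\R;L^4(B'))^2$. Let $K(t)=-i\mathbf 1_{t>0}\,e^{it\Delta}$, viewed as an operator from $L^{4/3}(B')$ to $L^4(B')$. It is norm continuous for $t>0$, and by \eqref{decay} its norm is at most $C\min(t^{-3/4},t^{-3/2})$. The pair $\mathbf u=(u,\bar u)$ solves $\mathbf u=\mathbf K*\mathbf F(\mathbf u)$, where
\[
\mathbf K=\operatorname{diag}(K,\bar K),\qquad
\mathbf F(w_1,w_2)=(Vw_1+gw_1^2w_2,\ Vw_2+gw_2^2w_1).
\]
Let $\varphi_\varepsilon(t)$ be a Gaussian approximate identity. Then $\mathbf K_\varepsilon=\mathbf K-\varphi_\varepsilon*\mathbf K$ tends to zero in $L^1$ with respect to the operator norm, and
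\[
\mathbf u=\varphi_\varepsilon*\mathbf u+\mathbf K_\varepsilon*\mathbf F(\mathbf u).
\]
Let $M=\|\mathbf u\|_X$. Fix $\varepsilon$ so that $\mathbf K_\varepsilon*\mathbf F$ is a contraction on the ball of radius $3M$ in $X$ and is bounded there by $M$. The function $\mathbf f_h=\varphi_\varepsilon(\cdot+h)*\mathbf u$ is entire in $h$, and $\|\mathbf f_h\|_X\le2M$ in a strip. The fixed point of $\mathbf w\mapsto\mathbf f_h+\mathbf K_\varepsilon*\mathbf F(\mathbf w)$ is therefore holomorphic in $h$ in that strip. For real $h$ it equals $\mathbf u(\cdot+h)$.

This gives the extension with values in $L^4(B')$. By Cauchy's estimates all time derivatives are bounded in a smaller strip. Interior elliptic estimates for $\Delta u=-i\pd_tu+F(u)$ and its conjugate now give successively bounds in $W^{2,4/3}\subset L^{12}$, in $W^{2,4}\subset L^\infty$, and in $W^{2,p}$.
\myendproof

\begin{lemma}[Unique continuation]\label{th:uc}
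Let $U\subset\R^3$ be open and connected. Let $w$ be a bounded holomorphic map from a strip to $(H^2\cap C_b)(U;\C^2)$, with $|\Delta w|\le C(|w|+|\pd_tw|)$. If $x_*\in U$ and $\sup_{t\in\R}|w(t,x)|=O(|x-x_*|^\ell)$ for every $\ell$, then $w=0$.
\end{lemma}

\myproof By the three lines theorem the vanishing of infinite order holds uniformly in a smaller strip. Regard $w$ as a function of $(\Re t,\Im t,x)\in\R^5$. It is harmonic in the first two variables, so $|\Delta_{\R^5}w|\le C(|w|+|\nabla w|)$. By the theorem of Aronszajn \cite{Ar}, an $H^2_{\rm loc}$ vector function which satisfies this inequality on a connected set, and has a zero of infinite order, vanishes identically.
\myendproof

\begin{lemma}\label{th:spec}
For $x\in\mathcal O$ we have $\spec u(\cdot,x)\subset[0,\infty)$.
\end{lemma}

\myproof Let $\varphi(t)$ be a Schwartz function with compact spectrum in $(-\infty,0)$. Put $v=\varphi*u$ and $f=\varphi*F(u)$. At the frequency $\omega=-k^2$, the two integral operators in \eqref{NR} have the kernels $-e^{\pm ik|x-y|}/(4\pi|x-y|)$, which are smooth in $k>0$. Let $Y$ be a spherical harmonic of degree $l$. Let $j_l$ and $h_l^\pm$ be the spherical Bessel and Hankel functions, so that $h_l^++h_l^-=2j_l$. For $\rho>R_0$, the component of $\hat v$ along $Y$ on the sphere $|x|=\rho$ equals both
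\[
-ik\,h_l^+(k\rho)M\quad\text{and}\quad ik\,h_l^-(k\rho)M,\qquad
M=\int\hat f(\omega,y)\,j_l(k|y|)\,\overline{Y(y/|y|)}\,dy .
\]
Here $M$ is a distribution in $\omega$. Hence $j_l(k\rho)M=0$ for every $\rho>R_0$, and so $M=0$. Thus $v=0$ for $|x|>R_0$. In $\mathcal O$ the function $v$ solves $(i\pd_t+\Delta)v=Vv$, so $v=0$ there by Lemma \ref{th:uc}.
\myendproof

\subsection{Expansion at the edge}

Let $I$ be a small interval of the edge inside $B$. Let $\cB$ be the ring of smooth functions $f(t,z)$ on $\R\times I$ with all derivatives bounded. Let $\cH\subset\cB$ be the subring of those with $\spec f(\cdot,z)\subset[0,\infty)$ for all $z$. Both rings are closed under differentiation. Put
\[
L=\log r,\qquad D=i\pd_t+\pd_z^2,\qquad \bar D=-i\pd_t+\pd_z^2,
\]
and let $\chi(\theta)$ be the indicator function of $|\theta|<\alpha/2$. If $\Delta_\perp$ is the Laplacian in $(x_1,x_2)$, the equation near $I$ reads
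\begin{equation}\label{edge}
(\Delta_\perp+D)u=Vu+\lambda\chi u^2\bar u .
\end{equation}

\begin{lemma}\label{th:exp}
For every $M\ge0$,
\[
u=\sum_{m\le M}\sum_k r^mL^k\,U_{m,k}(t,z,\theta)+O(r^{M+1/2}),
\]
uniformly in $t,z,\theta$, and this may be differentiated in $t$ and $z$. The sums are finite. Each $U_{m,k}$ is even in $\theta$, and is a finite sum of products of an element of $\cB$ and a $C^1$ function on the circle. The formal series solves \eqref{edge}, and $U_{m,k}(\cdot,\cdot,\pi)\in\cH$.
\end{lemma}

\myproof The coefficients of \eqref{edge} are smooth in $z$. By Lemma \ref{th:an} and difference quotients in $z$, all $\pd_t^i\pd_z^ju$ are bounded in $W^{2,p}$ near $I$. This gives the cases $M=0,1$.

Let $M\ge2$. By induction, $\Delta_\perp u=-Du+Vu+\lambda\chi u^2\bar u$ is a finite sum of terms $r^{m-2}L^kf(\theta)$, $2\le m\le M$, with coefficients in $\cB$, plus a remainder $O(r^{M-3/2})$. Each such term is $\Delta_\perp$ of $r^m$ times a polynomial in $L$. To find this polynomial one solves $((m+\pd_L)^2+\pd_\theta^2)v=L^kf$ on the circle, which raises the degree in $L$ by at most one. For the remainder, take its Newton potential on a disc, after subtracting from the kernel its Taylor polynomial of degree $M$ at the origin. The result is $O(r^{M+1/2})$. What is left of $u$ is harmonic in the disc, and we expand it in its Taylor series. All these operations are linear and commute with $\pd_t$ and $\pd_z$.

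The coefficients are unique, and hence even. At $\theta=\pi$ they are obtained one after another as uniform limits of functions in $\cH$, by Lemma \ref{th:spec} and A1.
\myendproof

It is convenient to replace $r^m$ by the Bessel series
\[
J_m=\sum_{j\ge0}\frac{m!\,(-D/4)^j}{j!\,(m+j)!}\,r^{m+2j},\qquad
\big((r\pd_r)^2+r^2D\big)J_m=m^2J_m ,
\]
which is an operator on functions of $(t,z)$. Let $\bar J_m$ be the same series with $\bar D$. Any formal series in $r$ and $L$ can be written uniquely as $f=\sum L^kJ_m[f]_{m,k}$, since the change of basis is triangular. Put $u_{m,k}=[u]_{m,k}$. Then
\begin{equation}\label{b}
b_{m,k}:=(-1)^mu_{m,k}\big|_{\theta=\pi}\in\cH .
\end{equation}
This is the only information on radiation that we shall use.

We have $r^2\Delta_\perp=(r\pd_r+\pd_L)^2+\pd_\theta^2$, and $r\pd_rJ_m-mJ_m$ is a combination of the $D^jJ_{m+2j}$ with $j\ge1$. So, with some constants $C_{m,k,j}$, equation \eqref{edge} becomes
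\begin{equation}\label{rec}
\begin{split}
(\pd_\theta^2+m^2)u_{m,k}+2m(k+1)u_{m,k+1}
={}&-(k+1)(k+2)u_{m,k+2}+\sum_{j\ge1}C_{m,k,j}D^ju_{m-2j,k+1}\\
&+[r^2Vu]_{m,k}+\lambda\chi\,[r^2u^2\bar u]_{m,k}.
\end{split}
\end{equation}

If all $u_{m,k}$ vanish, then $u=0$ by Lemma \ref{th:uc}. We exclude this case, and let $n$ be the least $m$ for which some $u_{m,k}\ne0$. The terms of order $n$ are harmonic, bounded and even. Hence they reduce to
\[
c(t,z)\,r^n\cos n\theta,\qquad c=b_{n,0}\in\cH,\qquad c\not\equiv0 .
\]
We set
\[
\nu=2n+2,\qquad N=n+\nu,\qquad e(m,k)=m-n-\nu k ,
\]
and call $e(m,k)$ the \emph{excess}.

\subsection{Normal form for the edge coefficients}

For $m\ge1$ let $\pi_mf=\frac1\pi\int_{-\pi}^\pi f\cos m\theta\,d\theta$. The free coefficients of the expansion are
\[
a_n=c,\qquad a_m=\pi_mu_{m,0}\quad(m>n).
\]
Give the variables $\pd_t^i\pd_z^ja_m$ and $\pd_t^i\pd_z^j\bar a_m$ the \emph{weight} $m-n+2i+j$. A polynomial in these variables is \emph{admissible} if its coefficients do not depend on $t$, and each monomial has exactly one more unbarred than barred factor. Its weight is the largest total weight of its monomials. A polynomial of negative weight is zero.

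Suppose that $m-m_1-m_2-m_3$ is positive and even, and define
\[
\Gamma(m_1,m_2,m_3;m)=\frac1{\sin\alpha}\int_{-\alpha/2}^{\alpha/2}\cos m_1\theta\,\cos m_2\theta\,\cos m_3\theta\,\cos m\theta\,d\theta .
\]
This is an average of eight terms $\sin l\alpha/(l\sin\alpha)$ with integers $l\ge1$. Therefore
\begin{equation}\label{Gamma}
\text{$\Gamma$ is a polynomial in $\cos\alpha$ over $\Q$, whose value at $\cos\alpha=1$ is $1$.}
\end{equation}
Let $\lambda'=\lambda\sin\alpha/(2\pi)\ne0$. Define $A_{m,k}$ by $A_{m,0}=a_m$ for $m\ge n$, by $A_{m,k}=0$ for $e(m,k)<0$, and by the recursion
\begin{equation}\label{model}
m(k+1)A_{m,k+1}=\lambda'\sum\Gamma(m_1,m_2,m_3;m)\,
\big[r^2(J_{m_1}A_{m_1,k_1})(J_{m_2}A_{m_2,k_2})(\bar J_{m_3}\bar A_{m_3,k_3})\big]_{m,0}.
\end{equation}
The sum is over all $m_i$ and all $k_1+k_2+k_3=k$. A term in which $D$ or $\bar D$ occurs $j$ times has $m=m_1+m_2+m_3+2+2j$, and so
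\begin{equation}\label{count}
e(m_1,k_1)+e(m_2,k_2)+e(m_3,k_3)+2j=e(m,k+1).
\end{equation}
Thus $A_{m,k}$ is admissible and homogeneous of weight $e(m,k)$.

\begin{lemma}[Normal form]\label{th:NF}
The difference $u_{m,k}-A_{m,k}\cos m\theta$ is an admissible polynomial of weight less than $e(m,k)$. Hence so is $b_{m,k}-A_{m,k}$.
\end{lemma}

\myproof The statement holds for $m=n$. For $m>n$ we prove the more precise statement
\[
u_{m,k}=a_{m,k}\cos m\theta+p_{m,k}+w_{m,k},
\]
where all terms are admissible and:
\begin{itemize}
\item $a_{m,k}=\pi_mu_{m,k}$, and $a_{m,k}-A_{m,k}$ has weight less than $e(m,k)$;
\item $p_{m,k}$ is a combination of the $\cos j\theta$ with $j<m$, of weight less than $e(m,k)$;
\item $w_{m,k}$ has weight at most $e(m,k+1)$.
\end{itemize}
Assume this for all orders below $m$, and consider the right side of \eqref{rec}.

The Taylor term of $V$ of order $i$ in $(x_1,x_2)$ is $r^i$ times an even trigonometric polynomial of degree at most $i$. So $[r^2Vu]_{m,k}$ is the sum of two parts. One is a combination of the $\cos j\theta$ with $j<m$, of weight less than $e(m,k)$. The other comes from the $w$'s and has weight less than $e(m,k+1)$.

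The terms $D^ju_{m-2j,k+1}$ have weight at most $e(m,k+1)$. Only their $w$ parts survive under $\pi_m$, and these have weight at most $e(m,k+2)$.

By \eqref{count} the cubic term has weight at most $e(m,k+1)$. Its part of exactly that weight is obtained by replacing each $u_{m_i,k_i}$ by $A_{m_i,k_i}\cos m_i\theta$.

We now use downward induction on $k$, starting where $u_{m,k}=0$ and $e(m,k)<0$. Applying $\pi_m$ to \eqref{rec} gives \eqref{model} for $a_{m,k+1}$, up to terms of weight less than $e(m,k+1)$. This proves the claim for $a_{m,k+1}$, and $a_{m,0}=A_{m,0}$ by definition. On even functions orthogonal to $\cos m\theta$, the operator $\pd_\theta^2+m^2$ is invertible and preserves the span of the $\cos j\theta$, $j<m$. The remaining part of \eqref{rec} therefore gives $p_{m,k}$ and $w_{m,k}$ with the stated properties.
\myendproof

The case $k=0$ of \eqref{model} will be used to solve for $\bar a_m$. For $m>n$ it reads
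\begin{equation}\label{level1}
(m+\nu)A_{m+\nu,1}=\lambda'\kappa_m\,(c^2\bar a_m+2|c|^2a_m)+\cdots,\qquad \kappa_m=\Gamma(n,n,m;m+\nu),
\end{equation}
where the omitted terms involve only $a_{m'}$, $\bar a_{m'}$ with $m'<m$ and their derivatives. By \eqref{Gamma} and A2, $\kappa_m\neq0$.

\subsection{The reduced system}

This subsection is purely algebraic. Let $\K$ be an algebraically closed field of characteristic zero. Let $q,d\in\K$, let $\sigma\in\{1,2\}$, and let $\mu\ge1$ be an integer. Introduce a variable $\tau$ and the operators
\[
D=\wt D=d\,\pd_\tau^2\quad\text{if }\sigma=1,\qquad D=-\wt D=d\,\pd_\tau\quad\text{if }\sigma=2 .
\]
A \emph{reduced solution} is a pair of families
\[
A_{m,k}=\beta_{m,k}\,\tau^{\mu-e/\sigma},\qquad \wt A_{m,k}=\wt\beta_{m,k}\,\tau^{-\mu-e/\sigma},\qquad e=e(m,k)\ge0,
\]
with coefficients in $\K$ and the following properties.
\begin{enumerate}
\item They satisfy \eqref{model} with $\lambda'=1$, with $q$ in place of $\cos\alpha$, and with $\wt A,\wt D$ in place of $\bar A,\bar D$. They also satisfy the equation obtained by exchanging $(A,D)$ and $(\wt A,\wt D)$. Moreover $\beta_{n,0}=\wt\beta_{n,0}=1$.
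\item There is an $e_*$ such that $\beta_{m,k}=0$ for $e>e_*$.
\item If $d\ne0$, then $e_*=\sigma\mu$, and $\beta_{m,k}=\wt\beta_{m,k}=0$ unless $e/\sigma$ is an integer.
\end{enumerate}
No bound is imposed on the $\wt\beta_{m,k}$. If $d=0$, the variable $\tau$ plays no role and we put $\tau=1$. We call the solution \emph{trivial} if $d=0$ and all coefficients of positive excess vanish. The normalization in 1 is no restriction. For general nonzero $\lambda'$, $\beta_{n,0}$, $\wt\beta_{n,0}$, it is achieved by dividing $\beta_{m,k}$ by $\lambda'^k\beta_{n,0}^{k+1}\wt\beta_{n,0}^k$, and $\wt\beta_{m,k}$ symmetrically.

\begin{proposition}\label{th:red}
If $q$ is transcendental over $\Q$, every reduced solution is trivial.
\end{proposition}

We first treat the case $q=1$, $\K=\C$. Put
\[
p=\sum_kL^kp_k=\sum L^kJ_mA_{m,k},\qquad \wt p=\sum_kL^k\wt p_k=\sum L^k\wt J_m\wt A_{m,k}.
\]
Define $\cD$ by $\cD J_m=(m/r)J_m$, and $\wt\cD$ likewise. Since $\Gamma=1$, the system becomes
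\begin{equation}\label{thin}
\cD\,\pd_Lp=r\,p^2\wt p,\qquad \wt\cD\,\pd_L\wt p=r\,\wt p^{\,2}p .
\end{equation}

\begin{lemma}\label{th:d}
For $q=1$ and $\K=\C$ there is no reduced solution with $d\ne0$.
\end{lemma}

\myproof By properties 2 and 3, each $p_k$ and each $\cD p_k$ is a polynomial in $(r,\tau)$. The first equation in \eqref{thin} gives
\[
\cD p_1=rp_0^2\,\wt p_0,\qquad 2\cD p_2=r(p_0^2\,\wt p_1+2p_0p_1\wt p_0).
\]
So $\wt p_0$ and $\wt p_1$ are rational functions of $(r,\tau)$. By homogeneity,
\[
\wt p_1=r^N\tau^{-\mu}\sum_{j\ge0}\phi_j(r^\sigma/\tau)^j,\qquad
r\,\wt p_0^{\,2}p_0=r^{N-1}\tau^{-\mu}\sum_{j\ge0}\psi_j(r^\sigma/\tau)^j,
\]
where $\psi_0=1$ and both series are rational. The second equation in \eqref{thin} gives $\wt\cD\wt p_1=r\wt p_0^{\,2}p_0$. We show that this is impossible, because $\wt\cD$ is a square root.

Apply the formal transform $r^m\mapsto m!\,\xi^m$. Let $\mathcal C$ be the Catalan series. We have the classical identities
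\[
\sum_j\binom{m+2j}{j}x^j=\frac{\mathcal C(x)^m}{\sqrt{1-4x}},\qquad
\sum_j\frac m{m+2j}\binom{m+2j}{j}x^j=\mathcal C(x)^m\qquad(m\ge1).
\]
With $x=-\wt D\xi^2/4$ they show that $\wt\cD$ becomes $\xi^{-1}(1+\wt D\xi^2)^{1/2}$. Next apply $\tau^{-l}\mapsto\eta^{l-1}/(l-1)!$, under which $\pd_\tau$ becomes $-\eta$. With $Y=\eta\xi^\sigma$ we obtain the identity of formal power series
\begin{equation}\label{sqrt}
\Psi=(1+dY^{2/\sigma})^{1/2}\,\Phi,
\end{equation}
where
\[
\Phi=\sum_j\phi_j\frac{(N+\sigma j)!}{(\mu-1+j)!}Y^j,\qquad
\Psi=\sum_j\psi_j\frac{(N-1+\sigma j)!}{(\mu-1+j)!}Y^j\ne0 .
\]

Let $Y_*\ne0$ be a zero of $1+dY^{2/\sigma}$. It is a simple zero. Let $\mathcal U$ be the set of formal series which are annihilated by a nonzero operator in $\C(Y)[\pd_Y]$ whose local monodromy at $Y_*$ is unipotent. This set contains the polynomials. It is closed under linear combinations, as one sees by taking least common left multiples, and under $\vartheta=Y\pd_Y$.

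We claim that $\Phi\in\mathcal U$. For large $j$, $\phi_j$ is a finite sum of terms $P(j)\gamma^j$ with $P$ a polynomial and $\gamma\ne0$. So it suffices to consider
\[
H=\sum_j\gamma^j\frac{(N+\sigma j)!}{(\mu-1+j)!}Y^j,\qquad\text{which solves}\qquad
(\vartheta+\mu-1)H-\gamma Y\prod_{l=1}^\sigma(\sigma\vartheta+N+l)H=\text{const}.
\]
If $\sigma=2$, this equation has no singular point other than $0$ and $\infty$. If $\sigma=1$, it is of first order, and the homogeneous equation has the rational solution $Y^{1-\mu}(1-\gamma Y)^{\mu-N-2}$. In both cases the differentiated equation has unipotent monodromy at $Y_*$. This proves the claim, and $\Psi\in\mathcal U$ in the same way.

The annihilator of least order of a series is a right factor of every annihilator. So the least annihilators of $\Phi$ and $\Psi$ both have unipotent monodromy at $Y_*$. But by \eqref{sqrt} they are conjugate by the square root, which multiplies the monodromy by $-1$. This is a contradiction.
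\myendproof

\begin{lemma}\label{th:0}
For $q=1$ and $\K=\C$, every reduced solution with $d=0$ is trivial.
\end{lemma}

\myproof Now $J_m=r^m$ and $\cD=\pd_r$. Put $y=Lr^\nu$, and write $p=r^nP(y,r)$ and $\wt p=r^n\wt P(y,r)$. The power of $r$ in $P$ and $\wt P$ is the excess. Thus $P\in\C[[y]][r]$, $\wt P\in\C[[y,r]]$, and $P(0,0)=\wt P(0,0)=1$. The system \eqref{thin} becomes
\begin{equation}\label{Peq}
\cL P=RP,\qquad \cL\wt P=R\wt P,\qquad R=P\wt P,
\end{equation}
where $\cL=(\delta+N)\pd_y$ and $\delta=r\pd_r+\nu y\pd_y$. A prime will denote $\pd_y$. At $r=0$ the recursion shows that $P$ and $\wt P$ equal the same series $Q(y)$, with
\begin{equation}\label{Qode}
\nu yQ''+NQ'=Q^3,\qquad Q(0)=1,\qquad Q'(0)=1/N .
\end{equation}
We must show that $P=\wt P=Q$.

Let $\mathbb F$ be the field of Puiseux series in $y$. The functions $R=\cL P/P$ and $\wt P=R/P$ are rational in $r$ over $\mathbb F$, and $R$ is bounded at $r=\infty$. Suppose that $R$ has a pole at $r_0\in\mathbb F$. Then $P$ has a zero there, of some order $j\ge1$, and $\wt P$ has a pole of order $l>j$. Note that $r_0\neq 0$. Put $h=r-r_0$.

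\medskip\noindent
\emph{Step 1: the pole does not move.} Suppose $r_0'\ne0$. We have $r_0-\nu yr_0'\ne0$, since otherwise $r_0=Cy^{1/\nu}$, which is not a zero of $P$ because $P(0,0)=1$. For $f\in\mathbb F$,
\[
\cL(fh^i)=-r_0'(r_0-\nu yr_0')\,i(i-1)fh^{i-2}+\cdots .
\]
Computing the coefficient of $h^{-2}$ in $R$ from each equation in \eqref{Peq}, we get $j(j-1)=l(l+1)$. This is impossible for $l>j$.

\medskip\noindent
\emph{Step 2: a fixed pole makes $Q^2$ rational.} Now $r_0\in\C$. So $\cL P/P$ has at most a simple pole, and $l=j+1$. Write
\[
P=fh^j(1+X_1h+\cdots),\qquad \wt P=\wt fh^{-j-1}(1+X_2h+\cdots),\qquad
R=\varrho h^{-1}+\varrho(X_1+X_2)+\cdots,
\]
where $\varrho=f\wt f$. The leading terms of \eqref{Peq} give $r_0jf'=\varrho f$ and $-r_0(j+1)\wt f'=\varrho\wt f$. Hence $\varrho'=\varrho^2/(r_0j(j+1))$. So for some $y_0\in\C$, with $w=y_0-y$,
\[
\varrho=\frac{r_0j(j+1)}w,\qquad \frac{f'}f=\frac{j+1}w,\qquad \frac{\wt f'}{\wt f}=-\frac jw .
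\]
The next terms of \eqref{Peq} give
\[
X_1'=\frac{(j-1)X_1+jX_2}{w}+k_1,\qquad X_2'=-\frac{(j+1)X_1+(j+2)X_2}{w}+k_2 ,
\]
where $k_1$ and $k_2$ are linear combinations of $w^{-1}$ and $w^{-2}$ over $\C$. Adding these equations, we find that $X=X_1+X_2$ solves $w\pd_wX=2X-w(k_1+k_2)$. Thus $X$ is a linear combination of $w^2$, $1$ and $w^{-1}$.

It follows that $R=R_\infty(y)+\sum_i\varrho_i(y)/(r-r_i)$, with constants $r_i\neq0$ and rational $\varrho_i$, and that the constant term of $R$ at each $r_i$ is rational in $y$. If there is at least one pole, then $R_\infty$ is rational. Hence so is $Q^2=R(y,0)$.

\medskip\noindent
\emph{Step 3: $Q^2$ is not rational.} Suppose it is. If $Q\sim C(y-y_*)^\gamma$ at a point $y_*\ne0$, with $\gamma$ not an integer, then \eqref{Qode} gives $\gamma-2=3\gamma$, which is absurd. So $Q$ is rational, and $Q\sim Cy^\gamma$ at infinity with an integer $\gamma$. The left side of \eqref{Qode} is $C\gamma(\nu\gamma+n)y^{\gamma-1}+o(y^{\gamma-1})$, and the right side is asymptotic to $C^3y^{3\gamma}$. The right side dominates if $\gamma\ge0$. The left side dominates if $\gamma\le-1$, since $\nu>n$. Both are impossible.

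\medskip\noindent
\emph{Step 4.} We conclude that $R$ has no poles, so $R=Q^2$. Write $P=QZ$ and $\wt P=Q/Z$, with $Z(y,0)=1$. By \eqref{Peq} and \eqref{Qode}, both $Z$ and $1/Z$ are annihilated by
\[
\mathcal M=\delta\pd_y+\Big(N+\frac{\delta Q}Q\Big)\pd_y+\frac{Q'}Q\,\delta .
\]
Since $\mathcal M(1/Z)=-Z^{-2}\mathcal MZ+2Z^{-3}Z'\,\delta Z$, we have $Z'\,\delta Z=0$. If $Z'=0$, then $\mathcal MZ=0$ and $Q'\ne0$ give $\delta Z=0$. So $\delta Z=0$ in either case, and the power series $Z$ is the constant $1$.
\myendproof

\noindent\textsc{Proof of Proposition \ref{th:red}:}
Consider the finite set consisting of $d$ and of the $\beta_{m,0}$, $\beta_{m,1}$ with excess $0<e\le e_*$. If all these numbers vanish, then \eqref{level1} gives $\wt\beta_{m,0}=0$ for $m>n$, by induction. By \eqref{model} and \eqref{count} the solution is then trivial.

Suppose they do not all vanish. As $q$ is transcendental, the order of vanishing at $q=1$ is a valuation on $\Q(q)$. Extend it to $\K$. For $\varkappa\in\K\setminus\{0\}$, the system is invariant by \eqref{count} under
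\[
\beta_{m,k}\mapsto\varkappa^e\beta_{m,k},\qquad \wt\beta_{m,k}\mapsto\varkappa^e\wt\beta_{m,k},\qquad d\mapsto\varkappa^2d .
\]
Choose $\varkappa$ so that all elements of our finite set lie in the valuation ring, and at least one is a unit. By \eqref{Gamma}, every $\Gamma$ is a unit with residue $1$. Nonzero rational numbers are units too. So \eqref{level1} shows inductively that all $\wt\beta_{m,0}$ lie in the valuation ring, and \eqref{model} then shows the same for all coefficients.

Passing to the residue field, we obtain a nontrivial reduced solution with $q=1$. Its coefficients generate a countable field of characteristic zero, which embeds in $\C$. This contradicts Lemma \ref{th:d} or Lemma \ref{th:0}.
\myendproof

\section{Rigidity}

We now follow the chart in the introduction. We begin with the modulus of the leading coefficient.

\begin{proposition}\label{th:mod}
The function $|c(t,z)|$ does not depend on $t$.
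\end{proposition}

\myproof At excess zero, Lemma \ref{th:NF} and \eqref{model} give
\[
b_{n+\nu k,k}=A_{n+\nu k,k}=\gamma_k\lambda'^k|c|^{2k}c ,
\]
where $\gamma_k$ is a polynomial in $\cos\alpha$ over $\Q$. Its value at $\cos\alpha=1$ is positive, so $\gamma_k\ne0$ by A2. By \eqref{b}, $f_k=|c|^{2k}c\in\cH$ for every $k$.

Fix $z$ with $c(\cdot,z)\not\equiv0$, and let $M=\sup_t|c|$. The holomorphic extensions to $\Im t>0$ satisfy $f_1^k=f_kc^{k-1}$ and $|f_k|\le M^{2k+1}$. Where $c\ne0$ we thus have $|f_1/c|^k\le M^{2k+1}/|c|$. Letting $k\to\infty$ gives $|f_1/c|\le M^2$. So $f_1/c$ is bounded and holomorphic. Its boundary values $|c|^2$ are real, and hence it is constant.
\myendproof

We shrink $I$ so that $|c|$ is bounded below, and put $\cR=\cH[1/c]$. This ring is closed under differentiation, and contains $\bar c=|c|^2/c$. By Lemma \ref{th:NF} and \eqref{level1}, for $m>n$,
\begin{equation}\label{solve}
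\begin{split}
a_m&=b_{m,0}+G_m,\\
c^2\bar a_m&=\frac{m+\nu}{\lambda'\kappa_m}\,b_{m+\nu,1}-2|c|^2a_m+G_m' .
\end{split}
\end{equation}
Here $G_m$ and $G_m'$ are admissible, have weight at most $m-n$, and involve only indices below $m$. By induction, all $a_m$ and $\bar a_m$ belong to $\cR$. Thus the conjugate coefficients also continue to the upper half-plane, with possible poles at the zeros of $c$.

We shall measure their size in two ways. Call $\deg:\cR\to[-\infty,\infty)$ a \emph{degree} if
\[
\deg(f+f')\le\max(\deg f,\deg f'),\qquad \deg(ff')\le\deg f+\deg f',\qquad \deg c^{-1}=-\deg c,
\]
and $\deg f\le0$ for $f$ independent of $t$. Note that then $\deg\bar c=-\deg c$. Define
\begin{equation}\label{slope}
s_0=\sup_{m>n}\ \frac{\max(\deg b_{m,0},\,\deg b_{m+\nu,1})-\deg c}{m-n}.
\end{equation}
For both degrees used below, $\deg\le0$ on $\cH$. So the supremum is attained if it is positive.

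\begin{lemma}\label{th:deg}
Let $s>0$ and $s\ge s_0$. Suppose that $\deg\pd_t^i\pd_z^jf\le\deg f+s(2i+j)$ whenever $f$ is one of the $a_m$, $\bar a_m$. Then every admissible polynomial $G$ of weight at most $w$ satisfies
\[
\deg G\le\deg c+sw,\qquad \deg\bar G\le-\deg c+sw .
\]
In particular, with $e=e(m,k)$,
\begin{equation}\label{lead}
\deg A_{m,k}\le\deg c+se,\qquad \deg\bar A_{m,k}\le-\deg c+se,\qquad
\deg(b_{m,k}-A_{m,k})<\deg c+se .
\end{equation}
\end{lemma}

\myproof It suffices to show that $\deg a_m\le\deg c+s(m-n)$ and $\deg\bar a_m\le-\deg c+s(m-n)$, since an admissible monomial has exactly one more unbarred than barred factor. These bounds hold for $m=n$. For $m>n$ they follow by induction from \eqref{solve} and \eqref{slope}. The last bound in \eqref{lead} uses Lemma \ref{th:NF}.
\myendproof

The next proposition answers the first question in the chart.

\begin{proposition}\label{th:zero}
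The function $c$ has no zero with $\Im t>0$ and $z\in I$. Consequently $c=c_0(z)e^{i\omega t}$ with a constant $\omega\ge0$.
\end{proposition}

\myproof Suppose that there are zeros, and take one whose multiplicity $\mu$ in $t$ is least. By Rouch\'e's theorem and minimality, the nearby zeros form a curve $t=t_0(z)$ of constant multiplicity $\mu$. This curve is smooth, by the implicit function theorem for $\pd_t^{\mu-1}c$. On a suitable subinterval $I'$, either $t_0'$ never vanishes or $t_0'\equiv0$. Put $\sigma=1$ in the first case and $\sigma=2$ in the second.

Every $f\in\cR$ has a Laurent expansion in $\tau=t-t_0(z)$ with coefficients smooth on $I'$. Let $-\deg f$ be the least exponent whose coefficient is not identically zero. This is a degree, and $\deg c=-\mu$. In the variables $(\tau,z)$, the derivatives $\pd_t$ and $\pd_z$ become $\pd_\tau$ and $\pd_z-t_0'\pd_\tau$. So Lemma \ref{th:deg} applies with $s=\max(s_0,1/\sigma)$.

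For $z_0\in I'$, let $\beta_{m,k}$ be the coefficient of $\tau^{\mu-se}$ in $A_{m,k}$ at $z_0$. Let $\wt\beta_{m,k}$ be the coefficient of $\tau^{-\mu-se}$ in $\bar A_{m,k}$. They are zero if the exponent is not an integer. We have $\beta_{n,0}\wt\beta_{n,0}=|c(\cdot,z_0)|^2\ne0$. By \eqref{lead}, $\beta_{m,k}$ is also the coefficient of $\tau^{\mu-se}$ in $b_{m,k}$, which is holomorphic. So $\beta_{m,k}=0$ for $se>\mu$.

Now take these leading coefficients in \eqref{model} and in its conjugate, using \eqref{count}. The operators $D$ and $\bar D$ raise the degree by at most $2/\sigma$. There are two cases.

If $s=1/\sigma$, then $D$ acts on leading terms as $t_0'(z_0)^2\pd_\tau^2$ when $\sigma=1$, and as $i\pd_\tau$ when $\sigma=2$. The operator $\bar D$ acts as $t_0'(z_0)^2\pd_\tau^2$ and $-i\pd_\tau$ respectively. We obtain a reduced solution with $d\ne0$.

If $s>1/\sigma$, the terms containing $D$ or $\bar D$ drop out, and we obtain a reduced solution with $d=0$. In this case $s=s_0$ is attained in \eqref{slope}. So we can choose $z_0$ such that some $\beta_{m,k}$ of positive excess is nonzero.

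Both cases contradict Proposition \ref{th:red}. Hence $c$ has no zeros. For each $z$, the function $\log|c(t,z)/c(0,z)|$ is then harmonic and non-positive in the upper half-plane, and vanishes on $\R$. It must equal $-\omega(z)\Im t$ with $\omega(z)\ge0$. So $c=c_0(z)e^{i\omega(z)t}$, and $\omega$ is constant because $\pd_zc$ is bounded.
\myendproof

Every element of $\cR$ now has spectrum bounded below. Since both $a_m$ and $\bar a_m$ lie in $\cR$, each $a_m$ has compact spectrum. We may therefore use the Titchmarsh convolution theorem \cite[Theorem 4.3.3]{Ho}. It states that nonzero bounded functions $f,f'$ with compact spectra satisfy $\min\spec(ff')=\min\spec f+\min\spec f'$. We turn to the second question in the chart.

\begin{proposition}\label{th:freq}
There is a point $z_0\in I$ at which every derivative $\pd_t^i\pd_z^ja_m$ is a constant multiple of $e^{i\omega t}$.
\end{proposition}

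\myproof For $f\in\cR$, the function $z\mapsto-\min\spec f(\cdot,z)$ is lower semicontinuous; its value is $-\infty$ where $f(\cdot,z)=0$. By Baire's theorem there is a $z_0$ at which it is continuous for all of the countably many functions $f=a_m,\bar a_m$. Define
\[
\deg f=-\min\spec f(\cdot,z_0).
\]
This is a degree, and $\deg c=-\omega$. The function $\pd_t^i\pd_z^jf(\cdot,z_0)$ is a uniform limit of linear combinations of translates of $f(\cdot,z)$ with $z$ arbitrarily near $z_0$. By the choice of $z_0$,
\begin{equation}\label{noloss}
\deg\pd_t^i\pd_z^jf\le\deg f,\qquad f=a_m,\ \bar a_m .
\end{equation}

Suppose that $s_0>0$, and apply Lemma \ref{th:deg} with $s=s_0$. Consider the ring of bounded functions of $t$ with compact spectrum in $[0,\infty)$. By the Titchmarsh theorem, those with spectrum in $(0,\infty)$ form a prime ideal. Let $\K\supset\C$ be the algebraic closure of the fraction field of the quotient. Let $\beta_{m,k}$ and $\wt\beta_{m,k}$ be the classes in $\K$ of
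\[
e^{i(se-\omega)t}A_{m,k}(\cdot,z_0)\qquad\text{and}\qquad e^{i(se+\omega)t}\bar A_{m,k}(\cdot,z_0).
\]
They are well defined by \eqref{lead}, and $\beta_{n,0}\wt\beta_{n,0}=|c_0(z_0)|^2\ne0$.

By \eqref{noloss} and \eqref{count}, the terms of \eqref{model} which contain $D$ or $\bar D$ have class zero. By \eqref{lead}, $\beta_{m,k}$ is also the class of $e^{i(se-\omega)t}b_{m,k}$. It therefore vanishes for $se>\omega$. It is nonzero for the index at which \eqref{slope} is attained. We have found a nontrivial reduced solution with $d=0$, contrary to Proposition \ref{th:red}.

Hence $s_0\le0$, and Lemma \ref{th:deg} applies with every $s>0$. Letting $s\to0$, we get $\deg a_m\le-\omega$ and $\deg\bar a_m\le\omega$. By \eqref{noloss} the same bounds hold for all derivatives. So the spectrum of $\pd_t^i\pd_z^ja_m(\cdot,z_0)$ is contained in $\{\omega\}$. A bounded function with this property is a multiple of $e^{i\omega t}$.
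\myendproof

We can now finish. By Lemma \ref{th:NF}, the coefficients $U_{m,k}$ of Lemma \ref{th:exp} and all their $z$-derivatives are admissible polynomials. By Proposition \ref{th:freq} they are multiples of $e^{i\omega t}$ at $z=z_0$. Put
\[
w=\pd_tu-i\omega u .
\]
Lemma \ref{th:exp} gives $\pd_z^jw=O(r^\ell)$ on the plane $z=z_0$, for all $j$ and $\ell$, uniformly in $t$. By Taylor's formula in $z$, $w$ vanishes to infinite order at the point $(0,0,z_0)$, uniformly in $t$.

The functions $\pd_tu$ and $iu$ both solve the linearized equation, and so
\[
(i\pd_t+\Delta)w=Vw+g\,(2|u|^2w+u^2\bar w).
\]
By Lemma \ref{th:an}, the pair $(w,\bar w)$ extends to a strip and satisfies the hypotheses of Lemma \ref{th:uc} on every large ball. Hence $w=0$. Thus $u=e^{i\omega t}Q$, where $Q\in H^1$ is even and solves \eqref{Qeq} with $E=-\omega\le0$. Together with Lemma \ref{th:limit}, this proves Theorems \ref{th:rigid} and \ref{th:main}.

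\end{document}
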